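\documentclass[11pt]{article}

\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Vmax}{V_{\rm max}}

\title{The largest empty rectangle in optimal time,\\
and faster algorithms for the largest empty box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a maximum-area empty axis-parallel rectangle amidst $n$ points in a rectangle can be computed deterministically in $O(n\log n)$ time and $O(n)$ space. This matches the lower bound for algebraic decision trees and closes a gap that dates from the mid-1980s. The best previous bounds were $O(n\log^2 n)$ for deterministic algorithms (Aggarwal and Suri, 1987) and $O(n2^{O(\log^* n)}\log n)$ for randomized ones (Chan, 2021).

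We also obtain a polynomial speedup in every higher fixed dimension $d$. For any $\eps>0$, a maximum-volume empty box can be computed deterministically in $O(n^{2+\eps})$ time for $d=3$, and in $O(n^{(2d+1)/3+\eps})$ time for $d\ge4$. The best previous exponents were $5/2$ and $(5d+2)/6$, respectively.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ points in an axis-parallel box $R\subset\RR^d$. The \emph{largest empty box} problem asks for an axis-parallel box of maximum volume that lies in $R$ and has no point of $S$ in its interior. In this paper we determine the complexity of this problem in the plane, and we lower the best known exponent in each dimension $d\ge3$.

We use the following conventions. Boxes and rectangles are open and axis-parallel, and they are \emph{empty} if they are disjoint from $S$. After scaling the axes and removing the points on the boundary, $R$ is the unit cube $U_d=(0,1)^d$. We write $\Vmax$ for the maximum volume of an empty box in $U_d$. The dimension $d\ge2$ is fixed, $n\ge2$, and general position is not assumed. Logarithms are binary, and $\alpha$ is the inverse Ackermann function. The algorithms run on a real RAM without the floor function.

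For the planar problem, Naamad, Lee and Hsu~\cite{NLH84} gave a quadratic algorithm in 1984. Chazelle, Drysdale and Lee~\cite{CDL86} reduced the time to $O(n\log^3n)$, and Aggarwal and Suri~\cite{AS87} to $O(n\log^2n)$. The latter has remained the best deterministic bound. More than thirty years later, Chan~\cite{Ch23} found a randomized algorithm with expected time $O(n2^{O(\log^*n)}\log n)$. From the other direction, algebraic decision trees need $\Omega(n\log n)$ steps~\cite{MOS85}.

In $\RR^d$ there can be $\Theta(n^d)$ inclusion-maximal empty boxes~\cite{BK10,DJ13}, and Backer and Keil~\cite{BK10} solved the problem in $O(n^d\log^{d-2}n)$ time by listing them. The problem is W[1]-hard with respect to $d$~\cite{GKWW12}, so the exponent is expected to grow with the dimension. Dumitrescu and Jiang~\cite{DJ16} asked whether it can be smaller than $d$. Chan~\cite{Ch23} showed that it can: his algorithms take $O(n^{5/2+\eps})$ time for $d=3$ and $O(n^{(5d+2)/6}\log^{O(1)}n)$ time for $d\ge4$. They optimize over the complement of a union of orthants in $\RR^{2d}$. The \emph{volume} of such a union can be computed with exponent about $2d/3$~\cite{Br12,Ch13}. As Chan points out, however, that method uses subtraction and does not carry over directly to maximization.

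Our starting point is the paper of Dumitrescu and Jiang~\cite{DJ13}. They proved that the minimum of $\Vmax$ over all $n$-point sets is $\Theta(1/n)$. (The constant is now known to lie between $\Omega(d)$~\cite{BC22} and $O(d\log d)$~\cite{We26}; we do not narrow that gap.) They then used the inequality $\Vmax\ge\frac1{n+1}$ to approximate the largest empty box, by trying polylogarithmically many shapes, each at $O(n)$ grid positions. We show that the same inequality is useful for exact computation, where it can replace the divide-and-conquer reductions of the earlier algorithms.

\paragraph{Results.}
\begin{description}
\item[(I)] In Section~\ref{sec:windows} we reduce the problem to local subproblems of total size $O(n\log^{d-1}n)$. In each of them the box must contain a given point, and its side lengths are known up to constant factors.

\item[(II)] In Section~\ref{sec:plane} we find a largest empty rectangle deterministically in $O(n\log n)$ time, which is optimal (Theorem~\ref{T1}). Matrix searching in the local subproblems would lose a factor $\alpha(n)$. We remove this factor by amortizing over the aspect ratios.

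\item[(III)] In Section~\ref{sec:box} we find a largest empty box deterministically in $O(n^{2+\eps})$ time for $d=3$, and in $O(n^{(2d+1)/3+\eps})$ time for $d\ge4$ (Theorem~\ref{T2}). The new tool is a cut that halves several coordinates at essentially the price of one. We do not know whether these exponents are optimal.
\end{description}

\section{Reduction to small windows}\label{sec:windows}

We first estimate $\Vmax$ up to a constant factor.

\begin{lemma}\label{L1}
An integer $0\le k\le\lceil\log(n+1)\rceil$ with $2^{-k}\le\Vmax\le4^d\,2^{-k}$ can be computed in $O(n\log^{d-1}n)$ time and $O(n)$ space.
\end{lemma}
\begin{proof}
A \emph{dyadic box} of shape $(e_1,\ldots,e_d)$ is a product of half-open intervals $[a_i2^{-e_i},(a_i+1)2^{-e_i})\subset[0,1)$ with integers $a_i,e_i\ge0$. Its \emph{level} is $\sum_ie_i$. Let $k$ be the least level of a dyadic box disjoint from $S$. By the pigeonhole principle $k\le k_0:=\lceil\log(n+1)\rceil$, and clearly $\Vmax\ge2^{-k}$. An open subinterval of $(0,1)$ of length $w$ contains a dyadic interval whose length is in $[w/4,w/2)$. Applying this to the sides of a largest empty box gives $2^{-k}\ge4^{-d}\Vmax$.

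To compute $k$, find the first $k_0$ binary digits of all coordinates by binary search, in $O(n\log n)$ time. Consider each of the $O(\log^{d-1}n)$ shapes of level $k_0$ in turn. Mark its occupied dyadic boxes in a table of size $2^{k_0}=O(n)$, and then repeatedly decrease $e_d$ by merging pairs of entries. The table halves each time, so this takes $O(n)$ time. Every shape of level at most $k_0$ is visited.
\end{proof}

A \emph{grid} is a set $u_1\mathbb Z\times\cdots\times u_d\mathbb Z$, where each spacing $u_i\le1$ is a power of $2$. Let $\G$ be the set of grids with
\begin{equation}\label{E1}
6^{-d}\,2^{-k}\le u_1\cdots u_d\le(4/3)^d\,2^{-k}.
\end{equation}
Each grid point $o\in U_d$ is the \emph{anchor} of a \emph{window}
$$W=U_d\cap\prod_{i=1}^d(o_i-5u_i,\,o_i+5u_i).$$
A box \emph{fits} this window if it lies in $W$ and contains $\prod_i(o_i-u_i,o_i+u_i)$.

\begin{lemma}\label{L2}
Every largest empty box fits a window of some grid in $\G$. There are $O(\log^{d-1}n)$ grids in $\G$. Each has $O(n)$ windows, and a point lies in at most $10^d$ of them. After $O(n\log n)$ preprocessing, the sets $S\cap W$ for all windows of one grid can be listed, sorted by the first coordinate, in $O(n)$ time and space.
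\end{lemma}
\begin{proof}
Let $\prod_i(a_i,b_i)$ be a largest empty box, and choose the spacings so that $3u_i\le b_i-a_i<6u_i$. Then \eqref{E1} holds by Lemma~\ref{L1}. The interval $[a_i+u_i,b_i-u_i]$ contains a multiple $o_i$ of $u_i$, and $o_i$ is within distance $5u_i$ of both $a_i$ and $b_i$. So the box fits the window anchored at $o$.

By \eqref{E1}, the sum of the nonnegative integers $\log(1/u_i)$ takes $O(1)$ values, all at most $\log n+O(1)$. This bounds the numbers of grids and windows. The bound $10^d$ is immediate. In the preprocessing we sort $S$ and compute $\log n+O(1)$ binary digits of each coordinate. The windows of a given grid that contain a given point are then found in constant time, and we append the points to their lists in sorted order.
\end{proof}

\section{An optimal algorithm for finding the largest empty rectangle}\label{sec:plane}

\begin{theorem}\label{T1}
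A maximum-area empty rectangle amidst $n$ points in a rectangle can be computed deterministically in $O(n\log n)$ time and $O(n)$ space.
\end{theorem}

A matrix $M$ is \emph{Monge} if $M(i,j)+M(i',j')\le M(i,j')+M(i',j)$ whenever $i<i'$ and $j<j'$. We use the following result.

\begin{lemma}[Klawe and Kleitman~\cite{KK90}]\label{L3}
Let $M$ be an $m_1\times m_2$ Monge matrix whose entries can be evaluated in constant time. Suppose that a prefix of each row is given, and that the prefix lengths do not increase from one row to the next. Then the minima of all these prefixes can be found in $O(m_1+m_2\,\alpha(m_1+m_2))$ time and linear space.
\end{lemma}

\paragraph{Outline of the algorithm.}
We process every window of every grid in $\G$ and return the largest empty rectangle encountered. It suffices that a largest empty rectangle be found whenever one fits the current window. As in earlier work~\cite{AS87,Ch23,CDL86}, the main case is that of a rectangle with two opposite corners on two monotone chains, and this leads to Monge matrices. By Lemma~\ref{L2} these matrices have $O(n\log n)$ rows and columns in total. At that point Chan's randomized linear-time version of Lemma~\ref{L3}~\cite{Ch21} would already give $O(n\log n)$ expected time. For the deterministic bound, we use the known aspect ratio to remove most columns before applying Lemma~\ref{L3}.

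\paragraph{Candidate rectangles in a window.}
Fix a window $W$ with $m$ points, in a grid with spacings $u$ (horizontal) and $v$ (vertical). Take the anchor $o$ as the origin, and write $W=(-l^*,r^*)\times(-b^*,t^*)$. Let $r_1<r_2<\cdots$ be the positive abscissas in $S\cap W$, followed by $r^*$. Let $l_1<l_2<\cdots$ be the absolute values of the negative abscissas, followed by $l^*$. Set
\begin{align*}
t_i^+&=\min\bigl(\{t^*\}\cup\{y:(x,y)\in S\cap W,\ 0\le x<r_i,\ y\ge0\}\bigr),\\
b_i^+&=\min\bigl(\{b^*\}\cup\{-y:(x,y)\in S\cap W,\ 0\le x<r_i,\ y\le0\}\bigr),
\end{align*}
and define $t_j^-$ and $b_j^-$ in the same way from the strip $-l_j<x\le0$. These four sequences are nonincreasing. Each rectangle
$$B_{ij}=(-l_j,r_i)\times\bigl(-\min(b_i^+,b_j^-),\ \min(t_i^+,t_j^-)\bigr)$$
lies in $W$ and is disjoint from $S$. Every empty rectangle in $W$ that contains $o$ is contained in some $B_{ij}$. Hence a largest empty rectangle that fits $W$ equals some $B_{ij}$.

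Let $\phi_i$ be the number of indices $j$ with $t_j^-\ge t_i^+$, and let $\psi_i$ be the number with $b_j^-\ge b_i^+$. Both are nondecreasing in $i$. All these sequences are computed by scanning and merging in $O(m+1)$ time.

If $j\le\min(\phi_i,\psi_i)$, then the height of $B_{ij}$ depends only on $i$, and for each $i$ we test the largest such $j$. If $j>\max(\phi_i,\psi_i)$, then the height depends only on $j$, and for each $j$ we test the largest such $i$. The two remaining cases, $\psi_i<j\le\phi_i$ and $\phi_i<j\le\psi_i$, are mirror images in the $x$-axis. We describe and analyze the first. Here the area of $B_{ij}$ is
$$M(i,j)=(r_i+l_j)(t_i^++b_j^-).$$
This formula defines a Monge matrix, because for $i<i'$ and $j<j'$,
\begin{multline*}
M(i,j)+M(i',j')-M(i,j')-M(i',j)\\
=(r_{i'}-r_i)(b_{j'}^--b_j^-)+(l_{j'}-l_j)(t_{i'}^+-t_i^+)\le0.
\end{multline*}

We test $j=\phi_i$ directly for each $i$. If $j<\phi_i$ and $b_{j+1}^-=b_j^-$, then $B_{i,j+1}$ is larger than $B_{ij}$. So we need only the columns $j$ with $b_{j+1}^-<b_j^-$, which we call \emph{corner columns}. Since the rectangle we seek fits $W$, we retain only the rows with $r_i\ge u$ and $t_i^+\ge v$, and the corner columns with $l_j\ge u$ and $b_j^-\ge v$. The retained columns are consecutive among the corner columns. Every retained row $i$ and retained column $j$ satisfy
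\begin{equation}\label{E2}
2u\le r_i+l_j\le10u,\qquad 2v\le t_i^++b_j^-\le10v.
\end{equation}

\paragraph{Staircase matrices.}
Each row must now be searched over an interval of retained columns, and both ends of this interval are nondecreasing in $i$. We split this band in the standard way~\cite{AK90}. Discard the rows whose interval is void. Take the first row, let the \emph{pivot} be the last column of its interval, and group together all rows whose intervals contain the pivot. Repeat with the remaining rows. The columns used by a group lie after the previous pivot and not after the next one, so each column is used by at most two groups.

A group gives two \emph{staircases}. In one, the columns are listed from the pivot in increasing order and the rows in decreasing order. In the other, the columns are listed from the pivot in decreasing order and the rows in increasing order. In both, $-M$ is Monge, each row is to be searched over a prefix, and the prefix lengths are nonincreasing. Thus Lemma~\ref{L3} finds the maxima of $M$ in a staircase, and it still applies after columns are deleted. The \emph{size} of a staircase is its number of rows plus its number of columns. The staircases of a window have total size $O(m+1)$ and are constructed in that time.

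\paragraph{Thinning a staircase.}
For retained columns $j'<j$, put $\Delta l=l_j-l_{j'}>0$ and $\Delta b=b_{j'}^--b_j^->0$. Then
$$M(i,j)-M(i,j')=\Delta l\,(t_i^++b_j^-)-\Delta b\,(r_i+l_{j'}).$$
Call the two columns \emph{critical} if
\begin{equation}\label{E3}
\frac{v}{5u}<\frac{\Delta b}{\Delta l}<\frac{5v}{u}.
\end{equation}
If they are not critical, then by \eqref{E2} one of them \emph{dominates} the other, that is, it is at least as large in every retained row. The violated inequality in \eqref{E3} tells us which one.

We scan the columns of a staircase in their listed order and maintain a \emph{leader}, initially the first column. Each new column is compared with the leader. If the two are not critical, the dominating one becomes the leader. If they are critical, the old leader is \emph{saved} and the new column becomes the leader. When the scan has processed the last column in the prefix of a row, we evaluate that row at the current leader. After the scan we apply Lemma~\ref{L3} to the saved columns.

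At all times, every scanned column is dominated by the leader or by a saved column. Therefore the maximum of every prefix is found. If the staircase has size $q$ and $z$ of its comparisons are critical, the time is $O(q+z\,\alpha(q))$.

\paragraph{Counting critical comparisons.}
In a single staircase all comparisons may be critical. The next two lemmas show that this cannot happen in many large staircases. The reason is that a tight cluster of corners is the same in all nearby grids that use it, whereas a given slope satisfies \eqref{E3} in only $O(1)$ grids.

If $j$ is a corner column, then $s=(-l_j,-b_{j+1}^-)$ is a point of $S$. We call it the \emph{owner} of $j$. If there is an earlier corner column, let $j'<j$ be the last one, and call its owner $s'$ the \emph{predecessor} of $s$. Since $b_j^-=b_{j'+1}^-$, we have
\begin{equation}\label{E4}
(-l_j,-b_j^-)=(x(s),y(s'))\qquad\text{and}\qquad y(s')<y(s)\le y(o).
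\end{equation}
When comparing different windows we use the original coordinates.

\begin{lemma}\label{L4}
Suppose that $s$ is an owner in two windows, with anchors $o_1,o_2$ and with predecessors $s_1',s_2'$. If $x(s_1')$ and $x(s_2')$ are both at most $\min(x(o_1),x(o_2))$, then $s_1'=s_2'$.
\end{lemma}
\begin{proof}
By the definition of $b_j^-$, the predecessor of $s$ in a window with anchor $o$ is a highest point of $S$ in the region $x(s)<x\le x(o)$, $y\le y(o)$. It is the rightmost of the highest points, because $b_{j'}^->b_{j'+1}^-$. By \eqref{E4} and the hypothesis, each of $s_1',s_2'$ lies in this region for both anchors. Hence they coincide.
\end{proof}

\begin{lemma}\label{L5}
The sum of $z\,\alpha(q)$ over all staircases, in all windows of all grids in $\G$, is $O(n\log n)$.
\end{lemma}
\begin{proof}
The sum of all sizes $q$ is $O(n\log n)$ by Lemma~\ref{L2}, so we can ignore staircases with $q<4$. A staircase has \emph{class} $\ell\ge1$ if $2^{2^\ell}\le q<2^{2^{\ell+1}}$. Fix a class that occurs, and put $\rho=2^{-2^{\ell-1}}$. Then $\alpha(q)=O(\ell)$, $1/\rho\le\sqrt q$, and $2^\ell=O(\log n)$.

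Consider a critical comparison of columns $j'<j$ that are $g$ positions apart among the corner columns. Let $s_0$ be the owner of $j$, and let $s_1,\ldots,s_{g+1}$ be its successive predecessors, so that $s_g$ is the owner of $j'$. Call the comparison \emph{short} if $g\le\ell$, the point $s_{g+1}$ exists, and $x(s_{g+1})-x(s_0)\le\rho u$.

After a critical comparison, the leader is the most recently scanned column. Hence the column intervals $[j',j]$ of the critical comparisons in one staircase have disjoint interiors. At most $q/\ell$ of them have $g>\ell$, and at most one lacks the point $s_{g+1}$. The intervals $(x(s_0),x(s_{g+1}))$ lie in a range of length $5u$ and cover it at most twice almost everywhere. So at most $10/\rho\le10\sqrt q$ of them are longer than $\rho u$. Altogether $O(q/\ell)$ critical comparisons are not short, and they contribute $O(q)$ to the sum.

To count the short comparisons of class $\ell$, divide $\G$ into $O(2^{-\ell}\log n)$ \emph{blocks}, each made of at most $2^{\ell-1}$ consecutive values of $\log(1/u)$. Consider two short comparisons from the same block, with the same $s_0$ and the same $g$. Let $o_1,o_2$ be their anchors and $u_1,u_2$ their horizontal spacings. In both comparisons the points $s_1,\ldots,s_{g+1}$ have abscissas at most
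$$x(s_0)+\rho\max(u_1,u_2)\le x(s_0)+\min(u_1,u_2)\le\min(x(o_1),x(o_2)).$$
The last inequality holds because the column of $s_0$ is retained in both windows. By Lemma~\ref{L4} and induction, the two sequences $s_0,\ldots,s_{g+1}$ are equal. By \eqref{E4}, the two comparisons have the same slope
$$\frac{\Delta b}{\Delta l}=\frac{y(s_1)-y(s_{g+1})}{x(s_g)-x(s_0)}.$$

A slope determines $v/u$ up to a constant factor by \eqref{E3}, and $uv$ is fixed up to a constant factor by \eqref{E1}. Thus a given block, point $s_0$, and number $g$ occur together in only $O(1)$ grids. In each grid, $s_0$ lies in $O(1)$ windows, and its column lies in $O(1)$ staircases of each window. So class $\ell$ has $O(2^{-\ell}\log n\cdot n\cdot\ell)$ short comparisons. Over all classes, these contribute
$$O\Bigl(n\log n\sum_{\ell\ge1}\ell^2\,2^{-\ell}\Bigr)=O(n\log n)$$
to the sum.
\end{proof}

\paragraph{Completing the proof of Theorem~\ref{T1}.}
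Every rectangle tested is empty, and by Lemma~\ref{L2} one of maximum area is among them. By Lemmas~\ref{L1} and~\ref{L2}, constructing the windows and the staircases and running the scans take $O(n\log n)$ time. By Lemma~\ref{L5}, so do the calls to Lemma~\ref{L3}. The grids are processed one at a time, in $O(n)$ space. \qed

\section{A faster algorithm for finding the largest empty box}\label{sec:box}

\begin{theorem}\label{T2}
Fix $d\ge3$ and $\eps>0$. A maximum-volume empty box amidst $n$ points in a box in $\RR^d$ can be computed deterministically in $O(n)$ space and in time
$$O(n^{2+\eps})\ \text{ if } d=3,\qquad O\bigl(n^{(2d+1)/3+\eps}\bigr)\ \text{ if } d\ge4.$$
\end{theorem}

\paragraph{Parameters.}
Assume that $\eps\le1$, and set
$$D=2d,\qquad E=\binom D2,\qquad
\kappa=\begin{cases}1&\text{if } d=3,\\ (D-2)/3&\text{if } d\ge4.\end{cases}$$
The exponent in the theorem is $\kappa+1+\eps$. Choose an integer $L\ge E+3$ so large that
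\begin{equation}\label{E5}
2^{(E+2)(\kappa+2)}\,2^{-\eps L}\,Q\le\tfrac12,\qquad\text{where } Q=(DL+1)(2^DDL+1)^E.
\end{equation}
Such an $L$ exists because $Q$ is a polynomial in $L$. It depends only on $d$ and $\eps$.

\paragraph{Obstacles and cells.}
By Lemma~\ref{L2} it suffices to find, in each window, a largest empty box containing the anchor. Take the anchor as the origin. As in~\cite{Ch23}, represent the box $\prod_i(-x_{2i-1},x_{2i})$ by the point $x\in\RR^D$. Its volume is
$$V(x)=\prod_{i=1}^d(x_{2i-1}+x_{2i}).$$
We call the indices $2i-1$ and $2i$ \emph{opposite}. An input point $s$ gives the \emph{obstacle} $p=(-s_1,s_1,\ldots,-s_d,s_d)$. The box contains $s$ exactly when $x_j>p_j$ for all $j$, and then we say that $p$ \emph{forbids} $x$. A point that no obstacle forbids is \emph{free}.

A \emph{cell} is a nonvoid set $C=\prod_{j=1}^D(y_j,z_j]$ with all $y_j\ge0$. The boxes in the window that contain the origin form a cell, and our task is to maximize $V$ over its free points. An obstacle $p$ is \emph{active} in $C$ if $p_j<z_j$ for all $j$. Its \emph{type} is then
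$$A(p)=\{j:p_j>y_j\}.$$
Only active obstacles forbid points of $C$, and an active obstacle forbids $x\in C$ exactly when $x_j>p_j$ for all $j\in A(p)$. A type never contains two opposite indices. In a subcell, an obstacle that remains active has the same type or a subset of it.

A cell is \emph{clean} if all types have size at least $2$. We can clean a cell in linear time without losing a free point. If some type is void, we discard the cell. Otherwise, for each obstacle of type $\{j\}$, we replace $z_j$ by $\min(z_j,p_j)$. This makes that obstacle inactive and changes no type.

\paragraph{Outline of the algorithm.}
We subdivide cells recursively at weighted medians, following the approach to Klee's measure problem in~\cite{Ch13,OY91}. Halving each of the $D$ coordinates reduces the number of obstacles that keep a type of size $s$ by a factor $2^s$. To reach an exponent near $D/3$ we need a factor $8$, so the types of size $2$ are the difficulty. They form a graph on the coordinates. We show that all coordinates in a connected component can be cut together, at essentially the price of one. This gives a factor $8$ for every edge that is not isolated. The isolated edges form a matching, and the next lemma handles matchings directly. Its proof adapts a method used for extremal polygons~\cite{AKMSW87,BDDG85}.

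\begin{lemma}\label{L6}
Suppose that $m$ obstacles are active in a cell, and that their types are edges of a matching on $\{1,\ldots,D\}$. Then $V$ can be maximized over the free points of the cell in $O(1+m\log n)$ time.
\end{lemma}
\begin{proof}
Extend the matching to a perfect matching. The set of free points is a product of planar regions, one for each edge. Since $V$ is increasing, we can restrict each region to its coordinatewise maximal points. There is at most one more of these than there are obstacles of that type, and they are found by sorting.

The matching and the opposite pairs together form disjoint alternating cycles, and $V$ is a product of independent factors, one for each cycle. Consider a cycle with matching edges $\{i_a,j_a\}$, $1\le a\le h$, where $j_a$ is opposite to $i_{a+1}$ and $a$ is taken modulo $h$. List the maximal points of the $a$th region as $(x_{i_a},x_{j_a})=(f_a(t),g_a(t))$, $t=1,2,\ldots$, with $f_a$ increasing and $g_a$ decreasing. We must maximize
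$$F(t_1,\ldots,t_h)=\prod_{a=1}^hF_a(t_a,t_{a+1}),\qquad F_a(t,t')=g_a(t)+f_{a+1}(t')>0.$$
For $s\le t$ and $s'\le t'$ we have
\begin{multline}\label{E6}
F_a(s,s')F_a(t,t')-F_a(s,t')F_a(t,s')\\
=\bigl(g_a(s)-g_a(t)\bigr)\bigl(f_{a+1}(t')-f_{a+1}(s')\bigr)\ge0.
\end{multline}
Thus $-\log F_a$ is Monge. If $t_1$ is fixed and the other $t_a$ are confined to intervals, we maximize $F$ by dynamic programming along the cycle. Each step computes the column minima of a Monge matrix, so by~\cite{AKMSW87} the time is linear in the total length of the intervals. Entries are compared without evaluating logarithms.

Let $\mathbf t$ be an optimum with $t_1$ fixed at the median of its range. By \eqref{E6}, $F(\mathbf s\wedge\mathbf t)F(\mathbf s\vee\mathbf t)\ge F(\mathbf s)F(\mathbf t)$, where $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum. If $s_1<t_1$, then $F(\mathbf s\vee\mathbf t)\le F(\mathbf t)$, and hence $F(\mathbf s\wedge\mathbf t)\ge F(\mathbf s)$. The case $s_1>t_1$ is symmetric. It therefore suffices to recurse on $\{\mathbf s\le\mathbf t:s_1<t_1\}$ and $\{\mathbf s\ge\mathbf t:s_1>t_1\}$. These share one index in each of the other coordinates. So the recursion has $O(\log n)$ levels, each of total size $O(m+1)$.
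\end{proof}

\paragraph{Cutting a component.}
Fix a clean cell $C_0$ with $m\ge1$ active obstacles. In the next two lemmas, types are taken in $C_0$. An active obstacle $p$ is \emph{intact} in a subcell $C=\prod_j(y_j,z_j]$ if
$$y_j<p_j<z_j\quad\text{for all } j\in A(p),$$
that is, if it is active in $C$ with the same type. Let $G(C)$ be the graph on $\{1,\ldots,D\}$ whose edges are the types of size $2$ of the intact obstacles. Passing to a subcell can only remove edges.

\begin{lemma}\label{L7}
Let $C\subset C_0$ be a cell, and let $K$ be a connected component of $G(C)$, possibly a single vertex. Suppose that the intact obstacles whose types meet $K$ have nonnegative weights with sum $\omega$. By splitting only the coordinates in $K$, we can find in $O(m\log n)$ time at most $2^D$ subcells that cover the free points of $C$, each of one of two kinds.
\begin{itemize}
\item At most two are \emph{regular}. In each of them, the intact obstacles whose types meet $K$ have weight at most $\omega/2$.
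\item The others are \emph{irregular}. Their graphs have fewer edges than $G(C)$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a spanning tree of $K$, with color classes $K_0\ne\emptyset$ and $K_1$. For a tree edge $\{i,j\}$, let $\Omega_{ij}$ be the union of the quadrants $(p_i,\infty)\times(p_j,\infty)$ of the intact obstacles of that type. Let $\sigma_{ij}$ be the monotone rectilinear path from $(y_i,z_j)$ to $(z_i,y_j)$ that follows the top side of $[y_i,z_i]\times[y_j,z_j]$, then the boundary of $\Omega_{ij}$, and then the right side. Every $(t_i,t_j)\in\sigma_{ij}$ satisfies
\begin{equation}\label{E7}
(t_i,z_i]\times(t_j,z_j]\subset\Omega_{ij}\qquad\text{and}\qquad(t_i,t_j)\notin\Omega_{ij}.
\end{equation}

We merge these paths into one rectilinear path $t(\tau)$ in $\RR^K$, with $(t_i(\tau),t_j(\tau))\in\sigma_{ij}$ for all tree edges and all $\tau$. Its coordinates in $K_0$ move monotonically from $y_j$ to $z_j$, and those in $K_1$ from $z_j$ to $y_j$. Start with one vertex of $K_0$, and add the other vertices one at a time as leaves. To add a leaf $j$ adjacent to $i$, traverse $\sigma_{ij}$ in the direction in which $t_i$ moves. Whenever $t_i$ first reaches a segment of $\sigma_{ij}$ parallel to the $j$th axis, pause all other coordinates and move $t_j$ along that segment. At all other times keep $t_j$ fixed. The resulting path has $O(m)$ segments.

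For each intact obstacle $p$ whose type meets $K$, choose $j\in A(p)\cap K$ and a time $\tau_p$ with $t_j(\tau_p)=p_j$. Let $\tau$ be a weighted median of these times, or any time if there are none. Split each coordinate $j\in K$ into the \emph{low} part $(y_j,t_j(\tau)]$ and the \emph{high} part $(t_j(\tau),z_j]$, and drop the void products.

If both ends of some tree edge are high in a subcell, then by \eqref{E7} the subcell has no free point, and we discard it. If both ends of some tree edge are low, then by \eqref{E7} no obstacle of that type is intact, so the subcell is irregular. At most two subcells remain. One is low on $K_0$ and high on $K_1$. By monotonicity of the path, $p$ can be intact there only if $\tau_p<\tau$. The other is high on $K_0$ and low on $K_1$, and $p$ can be intact there only if $\tau_p>\tau$. Both are therefore regular.
\end{proof}

We refer to this operation as \emph{cutting} $K$. It does not affect the other components of the graph. An edge is \emph{isolated} if it is a component by itself.

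\paragraph{One round of cuts.}
We now apply Lemma~\ref{L7} a constant number of times.

\begin{lemma}\label{L8}
Suppose that the active obstacles of $C_0$ have nonnegative weights $\mu(p)$ with sum $\bar\mu$. In $O(m\log n)$ time we can find $O(1)$ clean subcells that cover the free points of $C_0$, and for each subcell $C$ two integers $L\le b_C\le a_C\le3L$, with the following properties.
\begin{enumerate}
\item[\rm(i)] $\sum_C2^{-\kappa a_C-b_C}\le Q$.
\item[\rm(ii)] The obstacles intact in $C$ have weight at most $2^{E-b_C}\bar\mu$.
\item[\rm(iii)] Those among them whose type is not an isolated edge of $G(C)$ have weight at most $2^{E-a_C}\bar\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a tree of cuts rooted at $C_0$, according to a schedule given below, and then clean its leaves. At a node of the tree, let $c(p)$ be the number of cuts on the path from the root whose component meets $A(p)$. The next cut uses the weights $\mu(p)2^{c(p)}$. By Lemma~\ref{L7}, the sum of these weights over the intact obstacles does not increase when we pass to a regular child. It at most doubles when we pass to an irregular child. A path has at most $E$ irregular steps, since each removes an edge. So at every leaf $C$,
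\begin{equation}\label{E8}
\sum_{p\text{ intact in }C}\mu(p)\,2^{c(p)}\le2^E\bar\mu.
\end{equation}
Moreover, the number of leaves at depth $h$ is at most
$$\sum_{e=0}^{E}\binom he\,2^{De}\,2^{h-e}\le2^h(2^Dh+1)^E.$$

It now suffices to give a schedule with two properties. First, each leaf $C$ has depth $\kappa a_C+b_C\le DL$; this implies (i). Second, every obstacle intact in $C$ has $c(p)\ge b_C$, and has $c(p)\ge a_C$ unless its type is an isolated edge of $G(C)$; by \eqref{E8} this implies (ii) and (iii).

\medskip
\emph{Case 1: $d\ge4$.} For $j=1,\ldots,D$ in turn, repeat the following $L$ times: cut the component that currently contains $j$. Put $a_C=3L$ and $b_C=2L$, so that the depth is $DL=\kappa a_C+b_C$.

Let $p$ be intact in $C$, and let $J$ be the union of the components of $G(C)$ that meet $A(p)$. Components only split as we descend. Hence, for each $j\in J$, all $L$ cuts made for $j$ are counted in $c(p)$, and so $c(p)\ge L|J|$. Finally, $|J|\ge2$, with equality only if $A(p)$ is an isolated edge of $G(C)$.

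\medskip
\emph{Case 2: $d=3$.} Now $D=6$, and every type has size $2$ or $3$. A type of size $3$ contains one index from each opposite pair. We perform $L$ steps. Each step depends on the number of components that have an edge when the step begins.
\begin{itemize}
\item If there are three, they form a perfect matching. Cut all three. A type of size $3$ meets at least two of them.
\item If there are two, cut both. Together they have at least four vertices, so a type of size $3$ meets one of them.
\item If there is one, choose a vertex $j$ in it; if there is none, choose any $j$. Cut the component of $j$, and then the component of the index opposite to $j$. A type of size $3$ contains one of these two indices.
\end{itemize}
In every step, each edge of the graph lies in a component that is cut. Suppose that $s$ steps on the path to $C$ are of the first kind, and put $a_C=L+s$ and $b_C=L$. The depth is $2L+s=a_C+b_C$. An intact obstacle has $c(p)\ge L+s$ if its type has size $3$, and $c(p)\ge L$ if its type has size $2$. This suffices: if $s=0$ then $a_C=L$, and if $s>0$ then every edge of $G(C)$ is isolated.
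\end{proof}

\paragraph{Completing the proof of Theorem~\ref{T2}.}
A node of the recursion consists of a clean cell, its active obstacles, and a matching $\M$ on $\{1,\ldots,D\}$. The root is the cleaned cell of a window, with $\M=\emptyset$. An active obstacle is \emph{exempt} if its type belongs to $\M$. Give each active obstacle the weight
$$w(p)=2^{3L|A(p)|},$$
where the type is taken in the cell of the node. Let $\bar N$ be the weight of all active obstacles, and $N$ the weight of those that are not exempt.

If $N=0$, the node is a leaf, and we apply Lemma~\ref{L6}. Otherwise we apply Lemma~\ref{L8}, with $\mu(p)=w(p)/\bar N$ for exempt obstacles and $\mu(p)=w(p)/\bar N+w(p)/N$ for the others. Thus $\bar\mu=2$. Each resulting cell $C$ becomes a child. Its matching consists of the edges of $\M$ that are present in $G(C)$, together with all isolated edges of $G(C)$. This is indeed a matching, since an isolated edge meets no other edge of $G(C)$. No free point is lost, so the best value found at the leaves is the optimum.

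Let $N_C$ and $\bar N_C$ be the two total weights at the child $C$. An obstacle that is active but not intact in $C$ has a smaller type than before, so its weight has dropped by a factor of at least $2^{3L}\ge2^{a_C}$. An exempt obstacle that is active in $C$ must be intact, because $C$ is clean, and so it remains exempt. Consequently, every obstacle counted in $N_C$ was counted in $N$. If such an obstacle is intact, its type is not an isolated edge of $G(C)$. Parts (iii) and (ii) of Lemma~\ref{L8} now give
\begin{equation}\label{E9}
N_C\le2^{E+2-a_C}N,\qquad\bar N_C\le2^{E+2-b_C}\bar N.
\end{equation}
Define the potential of a node as $\Psi=N^{\kappa+\eps}\bar N$. By \eqref{E9}, Lemma~\ref{L8}(i), the inequality $a_C\ge L$, and \eqref{E5},
$$\sum_C\Psi_C\le2^{(E+2)(\kappa+2)}\,2^{-\eps L}\,\Psi\sum_C2^{-\kappa a_C-b_C}\le\frac\Psi2.$$
Hence the potentials of all nodes add up to at most twice the potential of the root. For a window with $m$ points this is $O(m^{\kappa+1+\eps})$.

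At an internal node $N\ge1$, so $\Psi\ge\bar N\ge1$. In particular, the recursion terminates. The work at an internal node, including the work at those of its children that are leaves, is $O(\bar N\log n)=O(\Psi\log n)$. The window therefore takes $O(1+m^{\kappa+1+\eps}\log n)$ time. By \eqref{E9} and $L\ge E+3$, the quantity $\bar N$ at least halves from parent to child, so a depth-first traversal uses $O(m+1)$ space.

Summing over the windows and grids of Lemma~\ref{L2} gives a total time of $O(n^{\kappa+1+\eps}\log^dn)$. Running the algorithm with $\eps/2$ in place of $\eps$ absorbs the logarithmic factor. \qed

\end{document}
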